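\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Recurrence of the Ehrenfeucht--Mycielski sequence]{Recurrence rate and normality of the Ehrenfeucht--Mycielski sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_n(x)$ be the time at which a binary sequence $x$ first returns to its prefix of length $n$. Call $x$ greedy if the first two occurrences of each word in $x$ are followed by different symbols. We prove that
$$\lim_{n\to\infty}\frac{\log R_n(x)}{n}=\log 2$$
for every greedy sequence, and that every greedy sequence is normal. In particular the Ehrenfeucht--Mycielski sequence is normal, which proves the balance conjecture for this sequence, posed in 1992. We also show that it contains all words of length $n$ after an exponential time.
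\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\{0,1\}^{\mathbb N}$, with the shift $\sigma$ and the usual metric, in which cylinders of length $n$ have diameter $2^{-n}$. For $x=(x_i)_{i\ge1}$ write $x|_n=x_1\cdots x_n$. The first return time of $x$, and the waiting time of $y\in\Sigma$ in $x$, are
\begin{align*}
R_n(x)&=\inf\{j\ge1:\sigma^j(x)|_n=x|_n\},\\
W_n(x,y)&=\inf\{j\ge0:\sigma^j(x)|_n=y|_n\}.
\end{align*}
We also use
$$T_n(x)=\max\{t:\text{no word of length $n+1$ occurs twice in }x|_t\}.$$

By a theorem of Ornstein and Weiss \cite{OW} (see also \cite{WZ}), $\frac1n\log R_n(x)$ converges to the entropy for almost every point of an ergodic measure. Thus the limit is $\log2$ for fair coin tossing. The exceptions are plentiful. Feng and Wu \cite{FW} showed that any prescribed lower and upper limits occur on a set of Hausdorff dimension one. Kim and Li \cite{KL} replaced $n$ by an arbitrary increasing scale and proved that the dimension is always zero or one. Such results do not determine the recurrence rate of an individual sequence.

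We determine this rate for a sequence that is defined by its own returns. Put $x_1=0$. Given $x|_t$, take its longest suffix (possibly empty) that has occurred earlier, and find the latest of the earlier occurrences. Let $x_{t+1}$ be the opposite of the symbol which followed that occurrence. The result,
$$x^*=010011010111000100001111\cdots,$$
was introduced by Ehrenfeucht and Mycielski \cite{EM} in 1992. They proved that every word occurs in $x^*$, and asked how random $x^*$ is. The assertion that each symbol has limiting frequency $1/2$ is known as the \emph{balance conjecture}.

Sutner \cite{Su} studied $x^*$ as a walk on the de Bruijn graphs. Computations suggest that its prefix of length $2^n$ is close to a de Bruijn word, but much less has been proved. Kieffer and Szpankowski \cite{KS} showed that all limit points of the frequency of a symbol lie in $[1/4,3/4]$, improving bounds in \cite{Mc,Su}. Krishna and Nandakumar \cite{KN} obtained partial results for words of length two. Herman and Soltys \cite{HS} bounded the time by which all words of length $n$ have appeared in terms of the Ackermann function. To our knowledge these are the best previous results.

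Call $x\in\Sigma$ \emph{greedy} if, for every word that occurs at least twice in $x$, the first two occurrences are followed by different symbols. For the empty word this means $x_1\ne x_2$. The sequence $x^*$ is greedy. Indeed, when $w$ occurs for the second time, the longest repeated suffix ends with $w$, so its only earlier occurrence ends where the first occurrence of $w$ does.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $n_0$ such that
$$2^{(1-\varepsilon)n}\le R_n(x)<T_n(x)-n\le2^{n+1}$$
for all greedy $x$ and all $n\ge n_0$. In particular,
$$\lim_{n\to\infty}\frac{\log R_n(x^*)}{n}=\lim_{n\to\infty}\frac{\log T_n(x^*)}{n}=\log2.$$
\end{theorem}

Recall that $x$ is \emph{normal} if every word $u$ has limiting frequency $2^{-|u|}$ in $x$. A counting argument, of the kind already used in \cite{Mc,Su}, gives the following consequence.

\begin{corollary}\label{normal}
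Every greedy sequence is normal. In particular, the Ehrenfeucht--Mycielski sequence is normal and the balance conjecture holds.
\end{corollary}

For the waiting times we obtain an exponential bound at every point and the exact rate at almost every point.

\begin{theorem}\label{waiting}
Let $x$ be greedy.

(i) $W_m(x,y)<2^{5m+1}$ for all $y\in\Sigma$ and $m\ge1$.

(ii) Let $0<\varepsilon\le1$. For all large $m$, the inequality $W_m(x,y)<2^{(1+\varepsilon)m}$ fails for at most $2^{(1-\varepsilon^2/200)m}$ words $y|_m$. Consequently
$$\dim_{\rm H}\left\{y\in\Sigma:\limsup_{m\to\infty}\frac{\log W_m(x,y)}{m}>(1+\varepsilon)\log2\right\}\le1-\frac{\varepsilon^2}{200},$$
and $\frac1m\log W_m(x,y)\to\log2$ for almost every $y$ with respect to the uniform Bernoulli measure.
\end{theorem}

We do not prove that $R_n(x^*)$ has exact order $2^n$, or that the factor $5$ in (i) can be replaced by $1+o(1)$.

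The main point of the proof is that a greedy sequence has a local linear structure. Away from a sparse set of exceptional words, the early occurrences of a word can be labelled by polynomials in $\mathbb F_2[Y]$. Passing from the second occurrence of an extension to the first then adds a polynomial $Y^a(1+Y)^b$ to the label. Every polynomial of degree $d$ is a sum of $o(d)$ such terms, and for this we adapt an argument of Kirichenko \cite{Ki} on Boolean functions. It follows that if one long extension of a word has been repeated, then all slightly shorter extensions have been repeated as well. An entropy inequality turns this local statement into Theorem~\ref{main}.

\section{Proof of the main result}

Fix a greedy sequence $x$. For $0\le k\le t$ put $x[t;k]=x_{t-k+1}\cdots x_t$. We say that this word \emph{occurs at time $t$}. For $t\ge1$ let $L_t$ be the largest $k$ such that $x[t;k]$ also occurs at an earlier time. Clearly $L_{t+1}\le L_t+1$.

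The de Bruijn graph $G_k$ has vertex set $\{0,1\}^k$. Each word of length $k+1$ is an edge from its prefix to its suffix. The sequence $x$ defines a walk on $G_k$, whose step $t\ge k+1$ uses the edge $x[t;k+1]$. This edge is used for the first time exactly when $L_t\le k$. A \emph{$k$-run} is a maximal interval $(s,t]$ of integers, with $s\ge k$, on which $L\le k$. Thus the steps in the $k$-runs list the edges of the walk without repetition.

We begin with the upper bound. It rests on the Eulerian argument familiar from the construction of de Bruijn words; compare \cite{Su}.

\begin{lemma}\label{runs}
(i) Every $k$-run $(s,t]$ is a closed walk, that is, $x[s;k]=x[t;k]$. This word occurs at least twice before time $t$.

(ii) By the time of the third occurrence of a word $v$, both $0v$ and $1v$ have occurred.
\end{lemma}

\begin{proof}
(i) Assume that the earlier $k$-runs are closed, and let $v=x[t;k]$. Step $t+1$ leaves $v$ along an edge that was used before. Since $x$ is greedy, $v$ must have occurred at least twice before time $t$, and both edges leaving $v$ have been used by time $t$. If the run were not closed, the number of used edges entering $v$ would exceed the number leaving $v$ by one. This is impossible, as only two edges enter $v$.

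(ii) At that time both edges leaving $v$ have been used. By (i), the used edges form closed walks together with at most one further walk, which ends at $v$. Hence two used edges enter $v$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{main}]
The first $n$-run is $(n,T_n(x)]$. It has at most $2^{n+1}$ steps, and by Lemma~\ref{runs} the word $x|_n$ occurs twice before its end. On the other hand, $x|_{n+1}$ does not occur twice by time $T_n(x)$. Therefore
\begin{equation}\label{RT}
R_n(x)<T_n(x)-n\le\min\{2^{n+1},R_{n+1}(x)\}.\qedhere
\end{equation}
\end{proof}

We turn to the lower bound. Fix $n\ge1$ and write $T=T_n(x)$, so that $L_T=n$ and $L_{T+1}=n+1$. Let $U$ be the set of factors of $x|_T$, and let $V$ be the set of words that occur at least twice before time $T$. Let $U_k$ and $V_k$ consist of their members of length $k$. The set $V$ is closed under taking factors. It contains $x|_n$ and no longer word.

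A set $A\subset\{0,1\}^k$ is \emph{Eulerian} if
$$\#\{a:au\in A\}=\#\{b:ub\in A\}\quad\text{for all }u\in\{0,1\}^{k-1}.$$
Equivalently, $A$ is a disjoint union of closed walks in $G_{k-1}$ without repeated edges.

\begin{lemma}\label{euler}
(i) For $|v|\le n$ the following are equivalent: $v\in V$; both $v0$ and $v1$ lie in $U$; both $0v$ and $1v$ lie in $U$.

(ii) $V_k$ is Eulerian for $1\le k\le n$, and $|V_n|\ge n/2$.

(iii) For $1\le l\le k\le n$, the words of $V_k$ have at least $|V_k|^{l/k}$ distinct prefixes of length $l$.
\end{lemma}

\begin{proof}
For $k\le n$, no $k$-run contains $T+1$. So $U_{k+1}$ is Eulerian by Lemma~\ref{runs}. Together with the greedy property, this gives (i).

Let $|v|=k$. The numbers $\#\{a:av\in U\}$ and $\#\{b:vb\in U\}$ are equal, and they are positive if $v\in U$. By (i), both equal $1_U(v)+1_V(v)$. For $|u|=k-1$, counting the pairs $(a,b)$ with $aub\in U$ in two ways gives
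$$\sum_a\big(1_U(au)+1_V(au)\big)=\sum_b\big(1_U(ub)+1_V(ub)\big).$$
Since $U_k$ is Eulerian, so is $V_k$.

In particular, $x|_n$ is an edge of a closed walk in $G_{n-1}$ of some length $q\le|V_n|$, and hence has period $q$. If $n>2q$, the first two occurrences of $x|_q$ are at times at most $2q$, and both are followed by $x_1$. Thus $q\ge n/2$, which proves (ii).

Let $\xi$ be uniformly distributed on $V_k$. By (ii), $\xi_1\cdots\xi_{k-1}$ and $\xi_2\cdots\xi_k$ have the same distribution. So the Shannon entropy $H$ satisfies
$$H(\xi_{i+1}\mid\xi_1\cdots\xi_i)\le H(\xi_{i+1}\mid\xi_2\cdots\xi_i)=H(\xi_i\mid\xi_1\cdots\xi_{i-1})$$
for $1\le i<k$. The chain rule now gives $H(\xi_1\cdots\xi_l)\ge\frac lk\log|V_k|$, and (iii) follows.
\end{proof}

Call $v\in V$ \emph{exceptional} if it is a prefix of $x$, or if its first two occurrences are preceded by the same symbol. Let $M_k$ be the set of exceptional words of length $k$. The first two occurrences of any other word of $V$ have different neighbouring symbols on both sides. The next lemma shows that exceptional words are rare.

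\begin{lemma}\label{rare}
For $1\le k\le n$ and every integer $P\ge1$,
$$|M_k|\le1+2^{P+2}+\frac{2|V_k|}{P}.$$
\end{lemma}

\begin{proof}
Let $v\in M_k$ be different from $x|_k$, and let $s<T$ be the time of its second occurrence. Then $L_s>k$, so $k<n$. The greedy property gives $L_{s+1}\le k$. Hence there is a $k$-run $(s,t]$ with $x[s;k]=v$. We have $t<T$ because $L_T=n$, and $L_t=k$ because $L_{t+1}>k$. Put
$$\ell(v)=\#\{i\in(s,t]:L_i=k\}\ge1.$$
The words $x[i;k+1]$ with $i<T$ and $L_i=k$ are distinct, and their suffixes of length $k$ lie in $V_k$. Different words $v$ give disjoint runs. So $\sum_v\ell(v)\le2|V_k|$, and at most $2|V_k|/P$ words have $\ell(v)>P$.

Now consider the closed walk $x[i;k-1]$, $s\le i\le t$, in $G_{k-1}$. Its steps with $L_i<k$ form complete $(k-1)$-runs, each of which is closed. Deleting them leaves a closed walk of length $\ell(v)$ through $x[s;k-1]$. At most $2^\ell$ vertices of $G_{k-1}$ lie on closed walks of length $\ell$. As $v$ is determined by this vertex and one more symbol, at most $2^{P+2}$ words have $\ell(v)\le P$.
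\end{proof}

The following two lemmas concern polynomials over $\mathbb F_2$. We call the polynomials $Y^a(1+Y)^b$, $a,b\ge0$, \emph{elementary}. For $C\subset S\subset\{0,\dots,r-1\}$ put $[S]=\sum_{i\in S}2^i$ and
$$g_{S,C}=Y^{[S\setminus C]}(1+Y)^{[C]}=\sum_{C'\subset C}Y^{[S\setminus C']}.$$
This is an elementary polynomial of degree $[S]$, and $g_{S,\emptyset}=Y^{[S]}$. The first lemma is a form of the covering argument of \cite{Ki}.

\begin{lemma}\label{cover}
Let $0<\delta<1$ and let $r$ be large. There is a family $\mathcal F$ of at most $2\delta\cdot2^r$ subsets of $\{0,\dots,r-1\}$ such that every polynomial of degree less than $2^r$ can be written as
$$\sum_{S\in\mathcal F}\big(g_{S,C_S}+\epsilon_S\,g_{S,\emptyset}\big),\qquad C_S\subset S,\quad\epsilon_S\in\mathbb F_2.$$
\end{lemma}

\begin{proof}
Select each subset independently with probability $\delta$. Then add every set $A$ for which no set $A\cup\{i\}$, $i\notin A$, was selected. The expected size of the resulting family is at most
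$$\delta2^r+\sum_A(1-\delta)^{r-|A|}=\delta2^r+(2-\delta)^r\le2\delta\cdot2^r.$$
Fix an outcome $\mathcal F$ of at most this size.

We attach one binary unknown to each subset $A$. If $A\in\mathcal F$, the unknown is $1+\epsilon_A$. Otherwise fix $i\notin A$ with $S=A\cup\{i\}\in\mathcal F$, and let the unknown be the indicator of $i\in C_S$. No other elements are put into the sets $C_S$. The coefficient of $Y^{[A]}$ in the sum is then the unknown attached to $A$, plus a function of the unknowns attached to sets of larger cardinality. Hence all coefficients can be prescribed, in order of decreasing $|A|$.
\end{proof}

Call a set $D\subset\mathbb F_2[Y]$ \emph{descending} if $f+g\in D$ whenever $0\ne f\in D$ and $g$ is an elementary polynomial of the same degree as $f$.

\begin{lemma}\label{descending}
Let $0<\delta<1$. There are arbitrarily large integers $d$ and $J$, with $d<J\le(1+12\delta)d$, having the following property: a descending set that contains a polynomial of degree $J$ contains every polynomial of degree $d$.
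\end{lemma}

\begin{proof}
Let $D$ be descending and $e\ge2$. Let $f\in D$ have degree $e+1$, and let $g$ be elementary of degree $e$. We claim that $D$ contains a polynomial of degree $e-2$ congruent to $f+g$ modulo $Y^{e-2}$.

The polynomials $Y^{e+1-b}(1+Y)^b$, $0\le b\le3$, are divisible by $Y^{e-2}$. Their coefficients of $(Y^e,Y^{e-1})$ take all four possible values. Adding a suitable one to $f$ gives $f'\in D$ of degree $e$ such that $f'+g$ has degree exactly $e-1$. Then $f'+g\in D$. Adding either $Y^{e-1}$ or $Y^{e-2}(1+Y)$ proves the claim.

Take $r$ and $\mathcal F$ from Lemma~\ref{cover}, and put
$$B=2^r,\qquad d=B^2,\qquad h=2|\mathcal F|B,\qquad J=d+3h.$$
Let $I=\{d+2,d+5,\dots,J-1\}$, and let $f\in D$ have degree $J$. Choose any elementary polynomials $g_e$ of degree $e$, $e\in I$. Applying the claim $h$ times, we find in $D$ a polynomial of degree $d$ congruent to $f+\sum_{e\in I}g_e$ modulo $Y^d$. It remains to show that $\sum_{e\in I}g_e$ can take every value modulo $Y^d$.

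Each residue class modulo $B$ contains exactly $2|\mathcal F|$ elements of $I$. So we can match the elements $e\in I$ bijectively with the triples
$$(q,S,\iota)\in\{0,\dots,B-1\}\times\mathcal F\times\{1,2\}$$
in such a way that $e\equiv q+[S]\pmod B$. For $g_e$ we allow the choices
$$Y^e\qquad\text{and}\qquad Y^{qB}(1+Y)^{e-qB-[S]}g_{S,C},\quad C\subset S.$$
The exponent of $1+Y$ is positive, because $qB+[S]<d<e$. All these choices are multiples of $Y^{qB}$. Since $(1+Y)^B=1+Y^B$, modulo $Y^{(q+1)B}$ they are congruent to
$$0\qquad\text{and}\qquad Y^{qB}(1+Y)^qg_{S,C},$$
respectively. Now $(1+Y)^q$ is invertible modulo $Y^B$. By Lemma~\ref{cover}, the sum of the $g_e$ belonging to a given $q$ can therefore be any multiple of $Y^{qB}$ modulo $Y^{(q+1)B}$. Choosing these terms for $q=0,1,\dots,B-1$ in turn, we obtain any residue modulo $Y^d$.
\end{proof}

We now show how descending sets arise from greedy sequences.

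\begin{proposition}\label{local}
Let $d$ and $J$ be as in Lemma~\ref{descending}, and let $J<k\le n$. Let $w$ be the prefix of length $k-J$ of a word $z\in V_k$. Suppose that $w$ is not a factor of any exceptional word of length at most $k$. Then $wu\in V$ for every word $u$ of length $d$.
\end{proposition}

\begin{proof}
Let $p_*+J<T$ be the time of the second occurrence of $z$. Let $\Omega$ be the set of times $p\le p_*$ at which $w$ occurs; we call them \emph{points}. Every point satisfies $p>k$, since otherwise $w$ would be a factor of the exceptional word $x|_k$. So for $a,b\ge0$ with $a+b\le J+1$, the occurrence of $w$ at $p$ can be extended by $a$ symbols to the left and $b$ symbols to the right. Points that give the same extended word form an \emph{$(a,b)$-class}.

If $a+b\le J$, the first two points of an $(a,b)$-class correspond to the first two occurrences of its extended word. These occurrences are before time $T$, and the word is not exceptional. Hence:
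\begin{enumerate}
\item[$(*)$] For $a+b\le J$, the first two points of an $(a,b)$-class lie in different $(a+1,b)$-classes and in different $(a,b+1)$-classes.
\end{enumerate}

\emph{Step 1: levels.} Say that a point is \emph{$(a,b)$-old} if it is not the first point of its $(a,b)$-class. There are only two symbols. So by $(*)$, for $a+b\le J$ the following are equivalent:
\begin{itemize}
\item $p$ is $(a+1,b)$-old;
\item at least two points precede $p$ in its $(a,b)$-class;
\item $p$ is $(a,b+1)$-old.
\end{itemize}
Thus, for $a+b\le J+1$, being $(a,b)$-old depends only on $a+b$.

For $0\le j\le J$, say that $p$ has \emph{level} $j$ if it is old for $a+b=j$ but not for $a+b=j+1$. Equivalently, $p$ is the second point of its $(a,b)$-class for one, and hence for every, pair with $a+b=j$. The first point of $\Omega$ is given level $-1$. The remaining points have no level. Note that $p_*$ has level $J$.

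\emph{Step 2: labels.} Let $p$ have level $j\ge0$. For $0\le i\le j$, let $\pi_i(p)$ be the first point of the $(i,j-i)$-class of $p$. This point has a level, which is less than $j$. Give the first point of $\Omega$ the label $f=0$, and define inductively
$$f(p)=f(\pi_0(p))+Y^j.$$
Then $f(p)$ has degree $j$. We claim that
\begin{equation}\label{label}
f(p)+f(\pi_i(p))=Y^{j-i}(1+Y)^i,\qquad0\le i\le j.
\end{equation}
We use induction on $j$, and for fixed $j$ induction on $i$. The case $i=0$ is the definition.

Suppose that \eqref{label} holds for some $i<j$. Let $q<q'$ be the first two points of the $(i,j-i-1)$-class of $p$. Both precede $p$, by Step 1. By $(*)$, exactly one of them lies in the $(i,j-i)$-class of $p$, and this one is $\pi_i(p)$. In the same way $\pi_{i+1}(p)\in\{q,q'\}$. If $\pi_i(p)=\pi_{i+1}(p)$, then $p$ would be $(i+1,j-i)$-old, contrary to its level. Hence
$$\{\pi_i(p),\pi_{i+1}(p)\}=\{q,q'\}.$$
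The point $q'$ has level $j-1$, and $\pi_i(q')=q$. By the induction hypotheses,
$$f(p)+f(\pi_{i+1}(p))=Y^{j-i}(1+Y)^i+Y^{j-1-i}(1+Y)^i=Y^{j-i-1}(1+Y)^{i+1}.$$
This proves \eqref{label}.

\emph{Step 3: counting.} By \eqref{label}, the set of labels is descending. It contains $f(p_*)$, which has degree $J$. By Lemma~\ref{descending} it contains all $2^d$ polynomials of degree $d$, so at least $2^d$ points have level $d$. Each of them is the second point of its $(0,d)$-class. They therefore give $2^d$ distinct words $wu\in V$ with $|u|=d$.
\end{proof}

\begin{proposition}\label{large}
For every $0<\eta<1$ there is $n_1$, independent of $x$, with the following property. If $n\ge n_1$, then there is $k$ such that
$$(1-\eta)n\le k\le n\qquad\text{and}\qquad|V_k|\ge2^{(1-\eta)k}.$$
\end{proposition}

\begin{proof}
Fix an integer $c\ge1/\eta$. Choose $d$ and $J$ from Lemma~\ref{descending}, with $\delta$ so small and $d$ so large that
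$$d-1-c(J-d)\ge(1-\eta)J.$$
Let $k\in\{0,\dots,n\}$ maximize $2^{ck}|V_k|$. Then
\begin{equation}\label{max}
|V_{k-i}|\le2^{ci}|V_k|\quad(0\le i\le k),\qquad|V_k|\ge|V_n|\ge n/2.
\end{equation}
Moreover $2^{(c+1)k}\ge2^{ck}|V_k|\ge2^{cn}$, so $k\ge(1-\eta)n$. In particular $k>J$ when $n$ is large.

We count the prefixes $w$ of length $k-J$ of the words of $V_k$. By Lemma~\ref{rare} and \eqref{max}, the number of those that are factors of an exceptional word of length at most $k$ is at most
$$(J+1)\sum_{i=0}^J|M_{k-i}|\le(J+1)^2\left(\frac{2(1+2^{P+2})}{n}+\frac{2^{cJ+1}}{P}\right)|V_k|.$$
Taking first $P$ and then $n_1$ large, we make this at most $2^{-d}|V_k|$. By Proposition~\ref{local}, each of the other prefixes has $2^d$ extensions in $V_{k-J+d}$. Their number is therefore at most
$$2^{-d}|V_{k-J+d}|\le2^{-d+c(J-d)}|V_k|.$$
Lemma~\ref{euler}(iii) now gives
$$|V_k|^{1-J/k}\le2^{1-d+c(J-d)}|V_k|\le2^{-(1-\eta)J}|V_k|,$$
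that is, $|V_k|\ge2^{(1-\eta)k}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
With $k$ as in Proposition~\ref{large}, we have $T_n(x)\ge|V_k|\ge2^{(1-\eta)^2n}$ for $n\ge n_1$. By \eqref{RT},
$$R_{n+1}(x)\ge2^{(1-\eta)^2n}-n.$$
Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{normal}]
Fix a word $u$ and $\eta>0$. Call a word \emph{bad} if the frequency of $u$ in it differs from $2^{-|u|}$ by more than $\eta$. By the large deviation bound for coin tossing, there is $\theta>0$ such that for large $n$ at most $2^{(1-\theta)n}$ words of length $n+1$ are bad.

Given a large $t$, choose $n$ with $T_{n-1}(x)<t\le T_n(x)$. Theorem~\ref{main} gives $t\ge2^{(1-\theta/2)n}$. The $t-n$ windows of length $n+1$ in $x|_t$ are distinct words, so only $o(t)$ of them are bad. Every occurrence of $u$ in $x|_t$, apart from $O(n)$ near the ends, lies in exactly $n+2-|u|$ windows. Averaging over the windows shows that the frequency of $u$ in $x|_t$ is within $\eta+o(1)$ of $2^{-|u|}$.
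\end{proof}

\section{Proof of the waiting time estimates}

We keep the notation $n$, $T$, $U$, $V$, and put $N=T-n\le2^{n+1}$. By Lemma~\ref{runs}(i), the word $x|_T$ has period $N$. Extend it to a two-sided sequence $\tilde x$ of period $N$. Let $\nu(v)$ be the number of positions in $\{1,\dots,N\}$ at which the word $v$ starts in $\tilde x$.

The factors of $\tilde x$ of length at most $n+1$ are those of $x|_T$, and $\nu(v)\le1$ when $|v|>n$. By Lemma~\ref{euler}(i), we have $\nu(v)\ge2$ if and only if $v\in V$. In that case $0v$, $1v$, $v0$ and $v1$ are all factors of $\tilde x$. Also,
\begin{equation}\label{early}
W_m(x,y)<N\le2^{n+1}\qquad\text{whenever }y|_m\in V.
\end{equation}
The next lemma is a weak form of Proposition~\ref{local} which holds without exceptions. We write $\bar a=1-a$.

\begin{lemma}\label{five}
If $w$ is a prefix or a suffix of a word of $V$ of length at least $|w|+5$, then $w0,w1\in V$.
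\end{lemma}

\begin{proof}
We may assume that the length is exactly $|w|+5$. The words of an Eulerian set have the same prefixes as suffixes. So in both cases $uw\in V$ for some $u$ of length $5$. Let $u$ end with $a'a$. Since each suffix of $uw$ has both left extensions, $\nu(w)\ge\nu(uw)+5\ge7$.

In this proof a \emph{point} is a position in $\{1,\dots,N\}$ at which $w$ starts in $\tilde x$. We say that a point is preceded or followed by a word if that occurrence of $w$ is.

Suppose that $wb\notin V$. Then exactly one point is followed by $b$. Whenever $vw\in V$, this point is preceded by $v$, because $vwb$ is a factor of $\tilde x$. In particular it is preceded by $u$. Hence the factors $\bar aw$ and $\bar a'aw$ are not in $V$. Let $q_0$ be the only point preceded by $\bar a$, let $q_1$ be the only point preceded by $\bar a'a$, and put $q=\max\{q_0,q_1\}$.

If $\nu(wv)\ge2$, then $\bar awv$ is a factor, so $q_0$ is followed by $v$. If $\nu(wv)\ge3$, then $\nu(awv)\ge2$, so $\bar a'awv$ is a factor and $q_1$ is also followed by $v$.

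Now let $\nu(wv)\ge4$, and let $c$ be the symbol such that $q_0$ is followed by $vc$. By the last paragraph, $\nu(wv\bar c)=1$. Hence $\nu(wvc)=\nu(wv)-1\ge3$, and $q_1$ is followed by $vc$ too. The single point followed by $v\bar c$ is thus different from $q_0$ and $q_1$. It is smaller than $q$, because it is one of the first two occurrences of $wv$ in $x$.

Start with $v$ empty and repeatedly replace $v$ by $vc$. Since $\nu(w)\ge7$, we obtain four distinct points smaller than $q$, all preceded by $a$. At least three of them exceed $1$, and so give occurrences of $aw$ in $x$ itself. Lemma~\ref{runs}(ii), applied to $w$ and to $aw$, now shows that $q_0<q$ and $q_1<q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{waiting}]
(i) Take $n=5m$. By Lemma~\ref{five}, we stay in $V$ if we delete the first five symbols of a word and append any symbol. Starting from $x|_n$ and doing this $m$ times, we can reach every word of length $m$. The assertion follows from \eqref{early}.

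(ii) Take $n=\lfloor(1+\varepsilon)m\rfloor-1$ and $E=\{0,1\}^m\setminus V$. By \eqref{early} it suffices to bound $|E|$. Suppose that $|E|>2^{(1-\varepsilon^2/200)m}$ for infinitely many $m$. Fix $\eta>0$, take such an $m$ large, and let $k$ be given by Proposition~\ref{large}.

By Lemma~\ref{euler}(ii) we can define, for every word $v$,
$$\psi(v)=\tfrac12\#\{b:vb\in V\}=\tfrac12\#\{a:av\in V\}.$$
This vanishes outside $V$. By Lemma~\ref{five}, any word has at most five suffixes, and at most five prefixes, with $\psi=1/2$.

Let $\xi$ be a uniform random word of $E$ followed by an independent uniform random word of $V_k$. Its length is $\ell=m+k$, and
$$\Delta:=\ell\log2-H(\xi)\le\left(\frac{\varepsilon^2m}{200}+\eta k\right)\log2.$$
For $0\le i\le j\le\ell$ put $\xi(i,j)=\xi_{i+1}\cdots\xi_j$. Let $Z$ be the number of pairs $i<j$ with $\xi(i,j)\in V$, and let $p_j=\mathbb P(\xi_{j+1}=1\mid\xi_1\cdots\xi_j)$.

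If $\psi(\xi(i,j))$ is $0$ or $1$, it equals $1_V(\xi(i,j+1))$. Otherwise it differs by $|p_j-\frac12|$ from the conditional expectation of this indicator given $\xi_1\cdots\xi_j$. Pinsker's inequality and the chain rule give $2\sum_j\mathbb E(p_j-\frac12)^2\le\Delta$. Hence
$$\left|\mathbb EZ-\mathbb E\sum_{0\le i\le j<\ell}\psi(\xi(i,j))\right|\le5\sum_{j<\ell}\mathbb E\left|p_j-\tfrac12\right|\le5\sqrt{\ell\Delta/2}.$$
Reading $\xi$ from right to left gives the same estimate for the sum over $0<i\le j\le\ell$. Subtracting, we obtain
$$\mathbb E\sum_{i=0}^{\ell}\psi(\xi(i,\ell))-\mathbb E\sum_{j=0}^{\ell}\psi(\xi(0,j))\le10\sqrt{\ell\Delta/2}.$$
The first sum is at least $k-4$, by Lemma~\ref{five}. The second is at most $m$, since $\xi(0,m)\notin V$. Thus $k-4-m\le10\sqrt{\ell\Delta/2}$. Divide by $m$, let $m\to\infty$ and then $\eta\to0$. This yields
$$\varepsilon^2\le\frac{(2+\varepsilon)\log2}{4}\,\varepsilon^2,$$
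which is false. The bound on the number of words follows.

For every $m_0$, the set in the dimension statement is covered by the cylinders of these words with $m\ge m_0$. This gives the bound on its Hausdorff dimension, and shows that it is a null set for the uniform Bernoulli measure. Finally, at most $2^{(1-\varepsilon)m}+1$ words $y|_m$ satisfy $W_m(x,y)\le2^{(1-\varepsilon)m}$. The Borel--Cantelli lemma then gives the matching lower limit for almost every $y$.
\end{proof}

\end{document}
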